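# Dimension reduction for doubling sets: log log n dimensions suffice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every $n$-point subset of Hilbert space of doubling dimension $d$ embeds with distortion $1+\varepsilon$ into Euclidean space of dimension $O_\varepsilon(d\log\log n)$. For bounded $d$, this improves the Johnson–Lindenstrauss bound exponentially. The embedding preserves all distances, with no snowflaking and no dependence on the spread, so it also preserves Čech and Vietoris–Rips persistent homology. Some dependence on $n$ is necessary: for bounded $d$ and bounded distortion, $\Omega(\log\log\log n)$ dimensions can be required.

## 1. Introduction

A metric space has *doubling dimension* at most $d$ if every ball can be covered by $2^d$ balls of half the radius. A map has *distortion* at most $D$ if, after rescaling, it multiplies every distance by a factor in $[1,D]$. Let $c_2(X)$ be the least distortion of an embedding of $X$ into Hilbert space.

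The Johnson–Lindenstrauss lemma [JL] embeds any $n$ points of Hilbert space in dimension $O(\varepsilon^{-2}\log n)$ with distortion $1+\varepsilon$. For persistent homology, Lotz [Lo] sought to replace $\log n$ by an intrinsic dimension. His Gaussian-width bound gives dimension $O(\varepsilon^{-2}\Delta^2d)$, where the *spread* $\Delta$ is the ratio of the largest distance to the smallest. Since $n\le(4\Delta)^d$, this bound in terms of $d$ does not improve on $\log n$.

The underlying question is due to Lang and Plaut [LP] and to Gupta, Krauthgamer and Lee [GKL]. Does a doubling subset of Hilbert space embed with dimension and distortion depending only on $d$? Naor and Ren [NR] list it as open in September 2026.

### Previous results

- Linear maps cannot give such an embedding (Indyk–Naor [IN]).
- Dimension independent of $n$ is possible for the *snowflaked* distance $|x-y|^\alpha$, $\alpha<1$ (Assouad [As], Naor–Neiman [NN]). This holds even with distortion $1+\varepsilon$ (Gottlieb–Krauthgamer [GK], Bartal–Recht–Schulman [BRS]).
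- For the original distance, Abraham, Bartal and Neiman [ABN] obtain dimension $O(d/\theta)$ with distortion $O(\log^{1+\theta}n)$. Chan, Gupta and Talwar [CGT] obtain dimension $O(d\log\log n)$ with distortion $O(\log n/\sqrt{\log\log n})$. Both results hold for all doubling metrics.
- At constant distortion, doubling subsets of $\ell_p$ can require dimension $\Omega(\log n)$ for $p>2$ [BGN], and $n^{\Omega(1)}$ for $p=1$ [LMN].

To my knowledge, no bound $o(\log n)$ was known in Hilbert space at constant distortion, even for bounded $d$.

### New results

**Theorem 1.** Let $X$ be a metric space with $n\ge3$ points and doubling dimension at most $d$, and let $0<\varepsilon\le1/2$. Then $X$ embeds with distortion at most $(1+\varepsilon)c_2(X)$ into Euclidean space of dimension
$$O\!\left(\varepsilon^{-4}\,d\,\log\frac{\log n}{\varepsilon}\right).$$
In particular, the distortion is at most $1+\varepsilon$ if $X\subset\ell_2$.

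**Theorem 2.** For every integer $k\ge1$ and every $D\ge1$, there is a set $X\subset\ell_2$ of doubling dimension at most $22$, with
$$|X|\le\exp\exp\big((41D)^{10k}\big),$$
that does not embed in $\mathbb R^k$ with distortion $D$.

Thus, for fixed $d\ge22$ and fixed distortion $D>1$, the worst-case dimension lies between $c\log\log\log n$ and $C\log\log n$. I do not close this gap, optimize the power of $\varepsilon$, or address running time.

Theorem 2 implies a negative answer to the Lang–Plaut question. I claim no priority for that qualitative statement. I recall an announced counterexample, attributed to OpenAI (2026), for which I cannot supply a verified reference. Two ideas in Section 6 come from that recollection: crossing coloured strips lifted in orthogonal directions, and maximizing one partial derivative before the other. The tapered columns and the explicit rate are added here, and the proof is self-contained.

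Krauthgamer, Lee, Mendel and Naor [KLMN] proved $c_2(X)=O(\sqrt{d\log n})$. Theorem 1 therefore gives the following improvement of [CGT].

**Corollary 3.** Every $n$-point metric space of doubling dimension $d$ embeds in Euclidean space of dimension $O(d\log\log n)$ with distortion $O(\sqrt{d\log n})$.

For bounded $d$, this distortion is optimal even with unrestricted dimension [GKL].

**Corollary 4.** Every $n$-point set $X\subset\ell_2$ of doubling dimension $d$ has an image $F(X)$, in the dimension of Theorem 1, whose Čech and Vietoris–Rips filtrations are multiplicatively $(1-\varepsilon)^{-1}$-interleaved with those of $X$.

*Proof.* A map between finite Euclidean sets that preserves distances within factors $1\pm\varepsilon$ preserves the smallest-enclosing-ball radius of every subset within the same factors [Lo, Theorem 4.1]. A simplex enters the Čech filtration at that radius, and the Rips filtration at half its diameter. ∎

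### Idea of the proof of Theorem 1

We build the embedding in layers, from coarse scales to fine ones. The difficulty is that a close pair of points sees the derivative of all the coarser layers. That derivative cannot be nearly isometric in every direction that may appear later.

Before adding a layer, we therefore precompose with a *flattening map*. This map is close to the identity and almost 1-Lipschitz, but its derivative on $X$ is close to a matrix $B$ of low rank. The old layers now see only the range of $B$, a small subspace known in advance.

The new layer restores the lost squared length $|v|^2-|Bv|^2$ in orthogonal directions. The resulting relative error is a weighted average of the old and new errors, so the errors of random projection do not accumulate.

The new layer uses Nash's twist [Na]. Related uses of normal perturbations and the local lemma appear in [NN, Ta], and local random projections appear in [GK, BRS]. Bate [Ba] studies qualitative dimension-reducing Lipschitz perturbations. The main new ingredient here is the quantitative flattening in Section 3.

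## 2. Preliminaries

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $\nabla f$ for the Jacobian. The letters $c,C$ denote positive absolute constants. An *$r$-net* is a maximal $r$-separated subset.

Besides [JL], we use four standard results.

- **Bourgain's theorem** [Bo]: $c_2(X)=O(\log|X|)$.
- **Kirszbraun's theorem:** a Lipschitz map from a subset of a Hilbert space into a Hilbert space extends to the whole space with the same Lipschitz constant.
- **Hanson–Wright inequality** [RV]: for a matrix $S\neq0$, a vector $\xi$ of independent uniform signs, and $0<t\le1$,
$$\mathbb P\big(\big||S\xi|^2-\|S\|_{HS}^2\big|>t\|S\|_{HS}^2\big)\le2\exp\big(-ct^2\|S\|_{HS}^2/\|S\|^2\big).\tag{1}$$
- **Lovász local lemma:** consider finitely many events determined by independent variables. Suppose each has probability at most $p$ and shares variables with at most $b$ events, itself included. If $epb\le1$, then all the events can be avoided simultaneously.

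### Reduction and parameters

It suffices to prove Theorem 1 for small $\varepsilon$, with $1+O(\varepsilon)$ in place of $1+\varepsilon$. We may assume $1\le d\le\log_2n$.

Compose an optimal Hilbert embedding with the Johnson–Lindenstrauss lemma, and call the image $X$ again. Then $X\subset\mathbb R^K$ with $K=O(\varepsilon^{-2}\log n)$. Iterating the doubling property and using Bourgain's theorem gives $\Lambda=O(\log n)$ such that, for $r>0$ and $t\ge1$,
$$\text{an $r$-separated subset of $X$ of diameter at most $tr$ has at most $(\Lambda t)^d$ points.}\tag{2}$$
We must embed this set with distortion $1+O(\varepsilon)$. Put
$$T=\lceil1/\varepsilon\rceil\ge2,\quad H=\lceil\log n\rceil+1,\quad L=3HT+1,\quad q=\max\{K,\Lambda,L\},\quad M=q^{C_0}.$$

In Sections 2–5, the notations $a\lesssim b$ and $a=\tilde O(b)$ mean that the norm of $a$ is at most $q^Cb$, where **$C$ is absolute and independent of $C_0$**. We choose the absolute constant $C_0$ last, much larger than the finitely many such exponents. Every hidden factor is then at most $M^{1/4}$. Note that $\log M=O(\log(\varepsilon^{-1}\log n))$.

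### Cutoffs

Given $\ell>0$, let $\mathcal G_a$, for $0\le a\le K$, be the grid of open cubes of side $\ell$ shifted by $\frac{a\ell}{K+1}(1,\dots,1)$. Every point is *deep* in a cube of some grid, meaning at distance at least $\ell/(2K+2)$ from its boundary. Indeed, each of the $K$ coordinates rules out at most one $a$.

Products of one-dimensional cutoffs give smooth functions $\chi_U$ with values in $[0,1]$, compactly supported in the cubes $U$, and equal to $1$ at points of $U$ at distance at least $\ell/(4K+4)$ from $\partial U$. Summing over all $K+1$ grids, put
$$\varphi_U=\chi_U\Big/\Big(\sum_{U'}\chi_{U'}^2\Big)^{1/2}.$$
The denominator is at least $1$, and $\sum_U\varphi_U^2=1$. Both $\chi_U$ and $\varphi_U$ have first derivatives $\tilde O(\ell^{-1})$ and second derivatives $\tilde O(\ell^{-2})$. Each point lies in at most $K+1$ cubes.

### The twist

For $s>0$, define $\Theta_s:\mathbb R^p\to\mathbb R^{2p}$ by
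$$\Theta_s(z)=s\big(\cos(z_i/s),\sin(z_i/s)\big)_{i\le p}.$$
It satisfies $|\Theta_s|=s\sqrt p$, $|\nabla\Theta_s\,v|=|v|$, $\nabla\Theta_s\,v\perp\Theta_s$, and $\|\nabla^2\Theta_s\|\le1/s$.

## 3. Flattening

**Lemma 5.** Let $x_1,\dots,x_N\in\mathbb R^K$ and $\rho>0$. There are a 1-Lipschitz map $g:\mathbb R^K\to\mathbb R^K$ and subspaces $E_i$ of dimension at most $C\log(2N)$ such that, for all $x$ and $i$,
$$|g(x)-x|\le8K\rho,\qquad \operatorname{dist}\big(g(x)-g(x_i),E_i\big)\le\frac{|x-x_i|^2}{\rho}.$$

*Proof.* **The map.** Put $\lambda=8\sqrt K\rho$. Consider tuples $(\nu_1,\dots,\nu_N)$ of probability measures on $\{-1,1\}^K$ whose average is the uniform measure. Let $b_i$ be the barycentre of $\nu_i$. Choose a tuple minimizing $\sum_i|x_i-\lambda b_i|^2$, and set $y_i=x_i-\lambda b_i$.

By first-order optimality, this tuple maximizes $\sum_{i,z}\nu_i(z)\langle y_i,z\rangle$ when the $y_i$ are held fixed. Linear programming duality gives numbers $c_i$ and $\psi(z)$ with
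$$\langle y_i,z\rangle\le c_i+\psi(z),$$
and with equality whenever $\nu_i(z)>0$. The function
$$w(y)=\lambda\max_{z\in\{-1,1\}^K}\big(\langle y,z\rangle-\psi(z)\big)$$
is convex and $\lambda\sqrt K$-Lipschitz. Its subdifferential satisfies
$$\lambda\operatorname{conv}(\operatorname{supp}\nu_i)\subset\partial w(y_i).\tag{3}$$

Let $g(x)$ be the minimizer of $w(y)+\frac12|x-y|^2$. Thus $g(x)=y$ exactly when $x-y\in\partial w(y)$. Monotonicity of $\partial w$ makes $g$ 1-Lipschitz. Also $|g(x)-x|\le\lambda\sqrt K=8K\rho$, and (3) gives $g(x_i)=y_i$.

**The subspaces.** Let $\Sigma_i$ be the covariance matrix of $\nu_i$. Let $E_i$ be the span of its eigenvectors with eigenvalue below $1/4$. Write $P$ for the orthogonal projection onto $E_i$, and suppose $p=\dim E_i\ge1$.

For independent $z,z'$ of law $\nu_i$, we have $\mathbb E|P(z-z')|^2\le p/2$. So $|P(z-z')|^2<p$ with probability at least $1/2$. For independent uniform $z,z'$ the mean is $2p$, and (1) bounds the probability of the same event by $2e^{-cp}$. Since $\nu_i$ is at most $N$ times the uniform measure,
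$$\tfrac12\le2N^2e^{-cp}.$$
Hence $p\le C\log(2N)$.

**The distance estimate.** Let $u\perp E_i$ with $|u|\le\rho$. Write $u=\lambda\Sigma_iv$ with $|v|\le4\rho/\lambda=1/(2\sqrt K)$. Then $(1+\langle z-b_i,v\rangle)\nu_i(z)$ is a probability measure with barycentre $b_i+\Sigma_iv$. By (3),
$$x_i-y_i+u\in\partial w(y_i).$$
Put $a=g(x)-y_i$. Monotonicity gives $\langle a,\,x-x_i-a-u\rangle\ge0$. Therefore
$$\langle a,u\rangle\le\langle a,x-x_i\rangle-|a|^2\le|x-x_i|^2.$$
Take the supremum over $u$. ∎

We now smooth and localize this map.

**Lemma 6.** There is an integer $m\le Cd\log M$ with the following property. For every $\sigma>0$ there is a smooth map $g:\mathbb R^K\to\mathbb R^K$ satisfying, everywhere,
$$|g(x)-x|\lesssim M\sigma,\qquad\|\nabla g\|\le1+\tilde O(1/M),\qquad\|\nabla^2g\|\lesssim1/\sigma.$$
Moreover, for each $x\in X$ there is a matrix $B(x)$ with
$$\|B(x)\|\le1,\qquad\operatorname{rank}B(x)\le m,\qquad\|\nabla g(x)-B(x)\|\lesssim1/M.$$

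*Proof.* Rescale so that $\sigma=1$. Let $Y$ be a $(1/M)$-net of $X$, and use grids of side $M^2$. We construct maps $G_0,\dots,G_K$ in order, each moving points by at most $8KM$.

At stage $a$, fix $U\in\mathcal G_a$. Consider the images of points of $Y$ under $G_{a-1}\circ\dots\circ G_0$ that lie in $U$. Their preimages in $Y$ have diameter $\tilde O(M^2)$, so there are at most $M^{4d}$ of them by (2). Apply Lemma 5 to these images with $\rho=M$, obtaining $g_U$. If there are none, let $g_U$ be the identity.

Put $\bar g_U(x)=\mathbb E\,g_U(x+Z)$, where $Z$ is a standard Gaussian vector. This map is smooth and 1-Lipschitz, moves points by at most $8KM$, and has $\|\nabla^2\bar g_U\|\le1$. Gaussian integration by parts gives
$$\nabla\bar g_U(y)=\mathbb E\big[(g_U(y+Z)-g_U(y))Z^{\mathsf T}\big].$$
At each of the selected images $y$, Lemma 5 shows that this matrix is within $\mathbb E|Z|^3/M\lesssim1/M$ of a matrix of rank at most $m$.

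Define
$$G_a(x)=x+\sum_{U\in\mathcal G_a}\chi_U(x)\big(\bar g_U(x)-x\big).$$
The cubes of one grid are disjoint. On $U$,
$$\nabla G_a=(1-\chi_U)I+\chi_U\nabla\bar g_U+\tilde O(1/M).$$
So $\|\nabla G_a\|\le1+\tilde O(1/M)$, and the product rule gives $\|\nabla^2G_a\|\lesssim1$. Since $K\le q$, the composition $g=G_K\circ\dots\circ G_0$ satisfies the three global bounds.

Each $y\in Y$ is deep in a cube $U$ of some grid $\mathcal G_a$. Before stage $a$ it has moved only $\tilde O(M)$, so $\chi_U=1$ near its image. Hence one factor in the chain rule for $\nabla g(y)$ is within $\tilde O(1/M)$ of a matrix of rank at most $m$. The same follows for $\nabla g(y)$, and then for $\nabla g(x)$ at every $x\in X$ by the second-derivative bound. The approximating matrix has norm at most $1+\tilde O(1/M)$, so we may rescale it to have norm at most $1$. ∎

## 4. Embedding a window of scales

**Proposition 7.** Let $r_0>0$ and $r_j=r_0M^{-5Tj}$. There is an $M$-Lipschitz map $f:\mathbb R^K\to\mathbb R^{k'}$, where $k'=O(\varepsilon^{-2}Td\log M)$ does not depend on $r_0$, with the following properties. For $x,x'\in X$ with $t=|x-x'|\in[r_L,r_0]$:

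1. $|f(x)-f(x')|\le6t$.
2. $|f(x)-f(x')|=(1\pm3\varepsilon)t$, unless $r_j\le t<M^5r_j$ for some $1\le j\le L$.

*Proof.* For $1\le j\le L+1$, take $g_j$ and $B_j$ from Lemma 6 with $\sigma=M^3r_j$. Set $g_0=\mathrm{id}$, $B_0=0$ and $f_{-1}=0$. Then $|g_j(x)-x|\lesssim M^4r_j$, and
$$\|B_j(x)-B_j(x')\|\lesssim1/M\quad\text{for }x,x'\in X\text{ with }|x-x'|\le\sqrt KM^2r_j.\tag{4}$$
Put $k=\lceil C_1\varepsilon^{-2}Td\log M\rceil$, with $C_1$ a large absolute constant, and $k'=k+m$. We construct $f_0,\dots,f_L$ successively and take $f=f_L$.

**Step 1: the layer at level $j$.** Use grids of side $M^2r_j$, and keep only the cubes that meet $X$. For each such cube choose $x_U\in X\cap U$, and set
$$Q_U=\big(I-B_j(x_U)^{\mathsf T}B_j(x_U)\big)^{1/2},\qquad\Psi_U(x)=\varphi_U(x)\,\Theta_{Mr_j}(Q_Ux).$$
Let $\Psi=(\Psi_U)_U$, with values in the orthogonal sum of copies of $\mathbb R^{2K}$. The properties of the twist give
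$$|\nabla\Psi(x)v|^2=\sum_U\varphi_U(x)^2|Q_Uv|^2+K(Mr_j)^2\sum_U|\nabla\varphi_U(x)v|^2.$$
The second term is $\tilde O(M^{-2})|v|^2$. Thus $\Psi$ is 2-Lipschitz on $\mathbb R^K$. For $x\in X$, (4) gives
$$|\nabla\Psi(x)v|^2=|v|^2-|B_j(x)v|^2+\tilde O(1/M)|v|^2.\tag{5}$$

Choose a linear isometry $J_U:\mathbb R^k\to\mathbb R^{k'}$ whose range is orthogonal to the range of $\nabla f_{j-1}(x_U)B_j(x_U)$. This is possible because the latter matrix has rank at most $m$. Let $A_U$ be a $k\times2K$ matrix with entries $\pm k^{-1/2}$, to be chosen in Step 3. Define
$$\mathcal A\big((u_U)_U\big)=\sum_UJ_UA_Uu_U,\qquad h_j=\mathcal A\Psi,\qquad f_j=f_{j-1}\circ g_j+h_j.$$

**Step 2: estimates valid for all choices of signs.** Since $\|A_U\|\le\sqrt{2K}$ and at most $K+1$ cubes contain any point,
$$|h_j|\lesssim Mr_j,\qquad\|\nabla h_j\|\lesssim1,\qquad\|\nabla^2h_j\|\lesssim1/(Mr_j).$$
The chain rule gives
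$$\sup\|\nabla f_j\|\le(1+1/L)\sup\|\nabla f_{j-1}\|+\sup\|\nabla h_j\|.$$
Since $L\le q$, it follows that $\|\nabla f_j\|\lesssim1$ uniformly in $j\le L$. In particular, $f$ is $M$-Lipschitz. Next,
$$\sup\|\nabla^2f_j\|\le4\sup\|\nabla^2f_{j-1}\|+\tilde O\big(1/(Mr_j)\big),\qquad|f_j-f_{j-1}|\lesssim M^4r_j.$$
Summing geometric series, we obtain, uniformly in $j$,
$$\|\nabla f_j\|\lesssim1,\qquad\|\nabla^2f_j\|\lesssim1/(Mr_j),\qquad|f-f_j|\lesssim M^4r_{j+1}.\tag{6}$$
So $\nabla f_j$ varies by $\tilde O(1/M)$ on any ball of radius $2r_j$.

Let $x\in X$. Since $r_{j-1}\ge M^{10}r_j$ for $j\ge1$, Lemma 6 and (6) give
$$\nabla f_j(x)=\nabla f_{j-1}(x)B_j(x)+\nabla h_j(x)+\tilde O(1/M).$$
For each $U\ni x$, (4) and (6) show that $\nabla f_{j-1}(x)B_j(x)$ is within $\tilde O(1/M)$ of $\nabla f_{j-1}(x_U)B_j(x_U)$. The range of the latter is orthogonal to that of $J_U$. Hence
$$|\nabla f_j(x)v|^2=|\nabla f_{j-1}(x)B_j(x)v|^2+|\nabla h_j(x)v|^2+\tilde O(1/M)|v|^2.\tag{7}$$
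For $j=0$ this is immediate.

**Step 3: choosing the signs.** Let $Y_j$ be an $(r_{j+1}/M)$-net of $X$. Call $(y,z)\in Y_j^2$ a *near pair* if $|y-z|\le M^6r_j$, allowing $y=z$. For each near pair, define
$$V_{y,z}=\operatorname{range}B_{j+1}(y)+\operatorname{span}\{z-y,\ g_{j+1}(z)-g_{j+1}(y)\}.$$
We claim that the signs can be chosen so that, for every near pair,
$$|\mathcal Au|^2=(1\pm\varepsilon)|u|^2\quad\text{for all }u\in\nabla\Psi(y)V_{y,z}+\operatorname{span}\{\Psi(z)-\Psi(y)\}.\tag{8}$$

The earlier levels are already fixed, and so are the $J_U$. Choose the signs at level $j$ independently and uniformly. For a fixed $u$, write $\mathcal Au=S\xi$, where $\xi$ lists the signs. Then
$$SS^{\mathsf T}=\frac1k\sum_U|u_U|^2J_UJ_U^{\mathsf T},$$
so $\|S\|_{HS}^2=|u|^2$ and $\|S\|^2\le|u|^2/k$.

The subspace in (8) has dimension at most $m+3$. Apply (1), with $t=\varepsilon/2$, on a $1/4$-net of its unit sphere. This shows that (8) fails for a given pair with probability at most $2\cdot9^{m+3}e^{-c\varepsilon^2k}$.

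That event depends only on the matrices $A_U$ for cubes containing $y$ or $z$. If the event for $(y',z')$ shares one of these matrices, then $y'$ and $z'$ lie within $3M^6r_j$ of $y$. By (2), the number of such pairs is at most
$$(6\Lambda M^{5T+7})^{2d}\le M^{18Td}.$$
For $C_1$ large, the local lemma proves the claim.

**Step 4: the errors do not accumulate.** Put $\varepsilon_j=\varepsilon+(j+1)M^{-1/2}$, so that $\varepsilon_j\le2\varepsilon$ for $j\le L$. We prove by induction that, for every near pair at level $j$,
$$|\nabla f_j(y)v|^2=(1\pm\varepsilon_j)|v|^2\qquad(v\in V_{y,z}).\tag{9}$$

Let $v\in V_{y,z}$ be a unit vector and put $b=|B_j(y)v|^2\in[0,1]$. By (5) and (8),
$$|\nabla h_j(y)v|^2=(1\pm\varepsilon)(1-b)+\tilde O(1/M).$$
This proves the case $j=0$, where $b=0$.

For $j\ge1$, choose $y'\in Y_{j-1}$ within $r_j/M$ of $y$. The vector $B_j(y')v$ belongs to the space $V_{y',y'}$ of level $j-1$. The induction hypothesis, (4) and (6) give
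$$|\nabla f_{j-1}(y)B_j(y)v|^2=(1\pm\varepsilon_{j-1})b+\tilde O(1/M).$$
By (7),
$$\big||\nabla f_j(y)v|^2-1\big|\le b\,\varepsilon_{j-1}+(1-b)\varepsilon+\tilde O(1/M)\le\varepsilon_j.$$
The hidden factors come only from (4)–(7), so they are uniform in $j$. This proves (9).

**Step 5: distances.** Every $t\in[r_L,r_0]$ falls into one of two cases.

*Case 1: $M^5r_{j+1}\le t\le r_j$, with $0\le j<L$.* Let $y,z\in Y_j$ be nearest to $x,x'$. They form a near pair. By (6) and Taylor's theorem,
$$f(x')-f(x)=\nabla f_j(y)(z-y)+\tilde O(t/M).$$
By (9), this vector has norm $(1\pm3\varepsilon)t$.

*Case 2: $r_j\le t<M^5r_j$, with $1\le j\le L$.* By (6),
$$f=f_{j-1}\circ g_j+h_j+\tilde O(t/M).$$
For the first term, take $y,z\in Y_{j-1}$ nearest to $x,x'$. They are within $t/M$ of these points and form a near pair at level $j-1$. Both $g_j(y)$ and $g_j(z)$ lie within $r_{j-1}$ of $y$. The increment of $f_{j-1}\circ g_j$ from $x$ to $x'$ is therefore
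$$\nabla f_{j-1}(y)\big(g_j(z)-g_j(y)\big)+\tilde O(t/M).$$
By (9), its norm is at most $2t$.

For the second term, use the nearest points of $Y_j$, which form a near pair at level $j$. Since $\Psi$ is 2-Lipschitz, (8) bounds the increment of $h_j$ by $3t$. Altogether, $|f(x)-f(x')|\le6t$. ∎

## 5. Proof of Theorem 1

We first make each window map negligible outside its window. We then average over shifted systems of windows.

**Confining a map.** Let $f$ be given by Proposition 7 on the window $[a,b]=[r_L,r_0]$. Our choice of $C_0$ ensures $k'\le M$. Let $I_p\subset\mathbb R$ be the closed $Ma$-neighbourhood of the set of $p$-th coordinates of $f(X)$. Define $\Gamma:\mathbb R^{k'}\to\mathbb R^{k'}$ by
$$\Gamma(u)_p=\int_0^{u_p}\mathbf 1_{\mathbb R\setminus I_p}(s)\,ds.$$
This map is 1-Lipschitz and moves points by at most $2nMa\sqrt{k'}$. Put
$$\hat f=\Theta_{b/\sqrt{k'}}\circ\Gamma\circ f.$$
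For $x,x'\in X$ at distance $t$, the distance $|\hat f(x)-\hat f(x')|$ is:

- **(a)** zero if $t\le a$;
- **(b)** at most $2b$ for every $t$;
- **(c)** at most $6t$ if $a\le t\le b$;
- **(d)** $(1\pm5\varepsilon)t$ if $nM^3a\le t\le b/M$ and $t$ lies in no interval $[r_j,M^5r_j)$.

For (a), $f$ is $M$-Lipschitz, so the interval between the two $p$-th coordinates lies in $I_p$. Parts (b) and (c) are immediate. For (d), $\Gamma$ changes the increment by at most $4nMa\sqrt{k'}\le\varepsilon t$. The resulting increment has norm at most $6b/M\le\varepsilon b/\sqrt{k'}$, so the twist multiplies its norm by a factor in $[1-\varepsilon,1]$.

**Summing over windows.** Use the logarithmic coordinate $\theta(t)=\log t/(5\log M)$, in which a window has length $TL$. For $\tau\in\{0,\dots,T-1\}$ and $i\in\mathbb Z$, let $\hat f_{\tau,i}$ be the map for the window
$$\theta\in\big[(\tau+iT)L,\ (\tau+(i+1)T)L\big].$$
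Fix $x_0\in X$ and define
$$F_\tau(x)=\sum_{i\in\mathbb Z}\big(\hat f_{\tau,i}(x)-\hat f_{\tau,i}(x_0)\big)\in\mathbb R^{2k'}.$$
The sum converges by (a) and (b).

Let $t=|x-x'|$ lie in the window $[a,b]$ of system $\tau$. Coarser windows contribute zero to $F_\tau(x)-F_\tau(x')$. Finer windows contribute at most $4a$ in total. So we always have
$$|F_\tau(x)-F_\tau(x')|\le10t.\tag{10}$$

Call $\tau$ *good* for $t$ if both of the following hold:

- $\lfloor\theta(t)\rfloor\not\equiv\tau\pmod T$.
- $\theta(t)$ is at distance at least $H$ from every window endpoint of system $\tau$.

Since $L\equiv1\pmod T$, every $\theta(r_j)$ in system $\tau$ is an integer congruent to $\tau$ modulo $T$. Also $M^{5H}\ge nM^3$. So for good $\tau$, part (d) applies and $4a\le\varepsilon t$. This gives
$$|F_\tau(x)-F_\tau(x')|=(1\pm6\varepsilon)t.\tag{11}$$

The first condition excludes one value of $\tau$. The second excludes at most one, because the endpoints are multiples of $L>2H$, and each multiple belongs to exactly one system.

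**Averaging.** Put $F=T^{-1/2}(F_0,\dots,F_{T-1})$. By (10) and (11),
$$\Big(1-\frac2T\Big)(1-6\varepsilon)^2\le\frac{|F(x)-F(x')|^2}{|x-x'|^2}\le(1+6\varepsilon)^2+\frac{200}T.$$
The distortion is $1+O(\varepsilon)$, and the dimension is $2Tk'=O(\varepsilon^{-4}d\log M)$. This proves Theorem 1. ∎

## 6. Proof of Theorem 2

The notation in this section is independent of Sections 2–5.

### The set

Put
$$N=\lceil(40D)^k\rceil,\quad\kappa=N^8,\quad\omega=N^{30\kappa},\quad L=\kappa\omega,\quad\ell_j=\omega^{-2j},\quad r_j=\omega\ell_j.$$
For $1\le j\le L$, let $W_j=N^{9(\kappa+1-s)}$, where $s\in\{1,\dots,\kappa\}$ and $s\equiv j\pmod\kappa$.

Write $p=(x,y)\in[0,1)^2$. The *cells* of level $j\ge0$ are the half-open grid squares of side $\ell_j$. At level $j\ge1$, also divide the square into half-open *rows* of height $r_j$ and *columns* of width $W_jr_j$. Colour the rows cyclically with $1,\dots,N$, and likewise the columns.

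Both colours are constant on each cell of level $j$. Each cell of level $j-1$ is tiled by *blocks* consisting of $N$ rows and $N$ columns of level $j$.

Let $\phi_j(x)$ equal $1/\omega$ at column edges and $1-1/\omega$ on the middle third of each column, and be linear in between. In $\mathbb R^2\oplus\mathbb R^{LN}$, with orthonormal vectors $e_{j,i}$ spanning the second summand, define
$$w_j^{\mathsf O}(p)=0,\qquad w_j^{\mathsf H}(p)=r_je_{j,\text{row colour}},\qquad w_j^{\mathsf V}(p)=r_j\phi_j(x)e_{j,\text{column colour}}.$$
For a word $\sigma\in\{\mathsf O,\mathsf H,\mathsf V\}^j$, put
$$S_\sigma(p)=p+\sum_{i\le j}w_i^{\sigma_i}(p),\qquad\operatorname{cost}(\sigma)=\sum_{i:\,\sigma_i=\mathsf V}9/W_i^2.$$
Call $\sigma$ *admissible* if its cost is at most $1$. The function $r_i\phi_i$ is $(3/W_i)$-Lipschitz. So for admissible $\sigma$, the map $S_\sigma$ is $\sqrt2$-Lipschitz on any set where the colours it uses are constant.

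Define
$$X=\{S_\sigma(p):\ \sigma\text{ admissible of length }L,\ p\in\ell_L\mathbb Z^2\cap[0,1)^2\}.$$
Padding words with $\mathsf O$ shows that every point $S_\sigma(p)$, with $\sigma$ admissible of length at most $L$, is within $2\ell_L$ of $X$. Also
$$|X|\le3^L\omega^{4L}\le\exp(\omega^2)\le\exp\exp(N^{10}).$$
Since $N\le(41D)^k$, this is the required size bound.

### The doubling dimension

The level-$j$ *label* of a point is its letter $\sigma_j$, together with the colour that letter uses, if any. Points with different level-$j$ labels are at distance at least $r_j/\omega=\ell_j$.

Let $Z\subset X$ have diameter at most $R$. Split it into at most $102^2$ pieces according to the position of $p$ in a grid of side $R/100$. At every level with $\ell_i>R$, the label is constant on $Z$.

Let $j$ be the first level with $\ell_j\le R$, if there is one. The components at later levels have total norm at most $2r_{j+1}\le R/100$. If $r_j\le R/100$, the level-$j$ component also has norm at most $R/100$. Otherwise $Z$ meets at most $102$ rows and $102$ columns of level $j$, and we split further according to its at most $205$ labels.

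By the $\sqrt2$-Lipschitz property, each piece has diameter at most $6R/100<R/4$. There are fewer than $2^{22}$ pieces. So the doubling dimension is at most $22$.

### Non-embeddability

Suppose $f:X\to\mathbb R^k$ multiplies all distances by factors in $[1,D]$. Extend it to a $D$-Lipschitz map of the ambient space.

A *state* of level $j$ is a pair $(\sigma,Q)$, with $\sigma$ admissible of length $j$ and $Q$ a cell of level $j$. Let $\alpha$ and $\beta$ be the means over $Q$ of $\partial_x(f\circ S_\sigma)$ and $\partial_y(f\circ S_\sigma)$. Then $|\alpha|^2,|\beta|^2\le2D^2$. Define the *score* of the state as
$$|\alpha|^2-8D^2\operatorname{cost}(\sigma).$$

Let $A_j$ be the largest score at level $j$. Appending $\mathsf O$ and applying Jensen's inequality gives $0\le A_0\le\dots\le A_L\le2D^2$. So some multiple $j_0\le L-\kappa$ of $\kappa$ satisfies
$$A_{j_0+\kappa}-A_{j_0}\le2D^2/\omega.\tag{12}$$
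The *deficit* of a state is $A_{j_0+\kappa}$ minus its score. It is nonnegative at all levels up to $j_0+\kappa$.

**Lemma 8.** Let $j_0<j\le j_0+\kappa$ and $W=W_j$. Suppose a state of level $j-1$ has deficit at most $1/(2N^6W^2)$ and vertical mean $\beta$. Then some state of level $j$ has deficit at most $N^{10}/W^2$ and vertical mean $\beta'$ satisfying
$$|\beta'|^2\ge|\beta|^2+\frac1{4N^6}.$$

*Proof.* Call the given state $(\sigma,Q)$, and put $r=r_j$. Its score is at least $-1$, so its cost is at most $3/8$. Hence $\sigma\mathsf H$ and $\sigma\mathsf V$ are admissible.

Let $F,F^{\mathsf H},F^{\mathsf V}$ be the compositions of $f$ with $S_\sigma,S_{\sigma\mathsf H},S_{\sigma\mathsf V}$ on $Q$. Let $\alpha^{\mathsf H},\alpha^{\mathsf V},\beta^{\mathsf V}$ denote the corresponding means on a uniformly random level-$j$ cell in $Q$.

**Means.** The map $F^{\mathsf H}$ is Lipschitz on each row, and $F^{\mathsf V}$ on each column. Both differ from $F$ by at most $Dr$. At column edges, $F^{\mathsf V}$ differs from $F$ by at most $Dr/\omega$. Integrating along rows, along columns, and across columns gives, respectively,
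$$|\mathbb E\alpha^{\mathsf H}-\alpha|,\quad|\mathbb E\beta^{\mathsf V}-\beta|,\quad|\mathbb E\alpha^{\mathsf V}-\alpha|\ \le\ 2D/\omega.$$
For each of these three pairs $(\gamma',\gamma)$, it follows that
$$\Big|\mathbb E|\gamma'|^2-|\gamma|^2-\mathbb E|\gamma'-\gamma|^2\Big|\le\frac{8D^2}\omega\le\frac1{2N^6W^2}.\tag{13}$$
Appending $\mathsf H$ costs nothing, and the resulting states have nonnegative deficit. Hence $|\alpha^{\mathsf H}|^2\le|\alpha|^2+1/(2N^6W^2)$. By (13),
$$\mathbb E|\alpha^{\mathsf H}-\alpha|^2\le N^{-6}W^{-2}.\tag{14}$$

**The vertical derivative must vary.** Suppose that $\mathbb E|\beta^{\mathsf V}-\beta|^2\le N^{-6}$. Choose a uniformly random block in $Q$. Within it, choose $y_i$ uniformly in the row of colour $i$, and $x_i$ uniformly in the middle third of the column of colour $i$.

Sum $\ell_j|\alpha^{\mathsf H}-\alpha|$ over the cells of the block met by the lines $y=y_i$. Add the sum of $\ell_j|\beta^{\mathsf V}-\beta|$ over the cells of the block met by the lines $x=x_i$. By (14) and our supposition, the expected total is at most
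$$N^2Wr\,\mathbb E|\alpha^{\mathsf H}-\alpha|+3N^2r\,\mathbb E|\beta^{\mathsf V}-\beta|\le4r/N\le r/10.$$
Fix a choice for which the total is at most $r/10$.

Put $u^{\mathsf H}=F^{\mathsf H}-x\alpha-y\beta$, and define $u^{\mathsf V}$ likewise. The averages of $u^{\mathsf H}$ on the two vertical edges of a cell differ by $\ell_j(\alpha^{\mathsf H}-\alpha)$. Also $u^{\mathsf H}$ is $4D$-Lipschitz on each row. By telescoping, its oscillation on each line $y=y_i$ within the block is at most $r/10+12D\ell_j\le r/9$. The same holds for $u^{\mathsf V}$ on each line $x=x_i$.

At $p=(x_{i'},y_i)$, the distance between $S_{\sigma\mathsf H}(p)$ and $S_{\sigma\mathsf V}(p)$ is $r/\omega$ if $i=i'$, and lies in $[1.4r,1.5r]$ otherwise. Both points are within $2\ell_L$ of $X$. So $|u^{\mathsf H}(p)-u^{\mathsf V}(p)|$ is at most $r/9$ if $i=i'$, and lies in $[r,2Dr]$ otherwise.

The points $c_i=u^{\mathsf H}(x_i,y_i)\in\mathbb R^k$ therefore satisfy
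$$r/2\le|c_i-c_{i'}|\le3Dr\qquad(i\ne i').$$
Comparing volumes gives $N\le(12D+1)^k$, a contradiction. Thus $\mathbb E|\beta^{\mathsf V}-\beta|^2>N^{-6}$, and (13) yields
$$\mathbb E|\beta^{\mathsf V}|^2\ge|\beta|^2+\tfrac12N^{-6}.\tag{15}$$

**Choosing the state.** By (13), the expected deficit of the random state with word $\sigma\mathsf V$ is at most
$$N^{-6}W^{-2}+72D^2/W^2\le N^2/W^2.$$
By Markov's inequality, its deficit exceeds $N^{10}/W^2$ with probability at most $N^{-8}$. Those states contribute at most $2D^2N^{-8}<\frac14N^{-6}$ to the left side of (15). One of the remaining states has the required properties. ∎

Start with a state of maximal score at level $j_0$. By (12), it satisfies the hypothesis of Lemma 8. For $j_0<j<j_0+\kappa$ we have $W_{j+1}=W_j/N^9$, so
$$N^{10}/W_j^2\le1/(2N^6W_{j+1}^2).$$
We can therefore apply the lemma $\kappa$ times. The final state has
$$|\beta|^2\ge\frac{\kappa}{4N^6}=\frac{N^2}4>2D^2,$$
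which is impossible. This proves Theorem 2. ∎
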